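\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\prism}{{\mathbf{\Delta}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\et}{\text{\rm \'et}}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
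\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}

\title{Galois representations, $\varphi$-modules and projective prisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on the prismatic envelope of a smooth projective scheme of relative dimension at least two containing a line, a Frobenius structure on a vector bundle forces a unique descent to a prismatic $F$-crystal. It follows that for every $p$-adic field there is a single non-affine prism on which \'etale $\varphi$-modules are equivalent to Galois representations, and Breuil--Kisin modules are equivalent to crystalline lattices of all weights, with no group action and no monodromy operator.
\end{abstract}

\maketitle

\section{Introduction}

Fontaine \cite{Fo} described the representations of the Galois group of a $p$-adic field $K$ by modules with two structures, a Frobenius $\varphi$ and an action of a group $\Gamma$. The Frobenius accounts for the Galois group of an infinitely ramified extension of $K$, and $\Gamma$ brings one back down to $K$.

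The same division occurs in integral $p$-adic Hodge theory. Kisin \cite{Ki} embedded lattices in crystalline representations into Breuil--Kisin modules, which carry only a Frobenius. Beyond Hodge--Tate weights $\{0,1\}$ his functor is not essentially surjective. To obtain a classification one adds a differential operator \cite{Ki} or a Galois action \cite{Liu,Ga}, and over a base of positive dimension one also adds a connection. Prisms explain these additions. By Wu \cite{Wu} and Bhatt--Scholze \cite{BS2}, Galois representations are Laurent $F$-crystals on the prismatic site, and by \cite{BS2} crystalline lattices are prismatic $F$-crystals. The value of a crystal on one prism is a $\varphi$-module, and the second structure stands in for the descent datum.

We show that the second structure becomes unnecessary if the prism is allowed to be projective. Projective space over $W=W(k)$ has the Frobenius lift $x_i\mapsto x_i^p$. A closed subscheme $X$ which stays away from the Teichm\"uller points has a prismatic envelope $\fD$ in it. This is a formal scheme covered by prisms, so $\varphi$-modules on it make sense.

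\begin{theorem}\label{main}
Let $k$ be a perfect field of characteristic $p$ and $K$ a finite totally ramified extension of $W[\frac1p]$. Let $X$ be a smooth projective $\cO_K$-scheme with geometrically connected fibres of dimension $n\geq 2$. Let $X\subset\PP^m_W$ be a good embedding, with prismatic envelope $\fD$. Consider the evaluation functors
\begin{align*}
\mathrm{ev}&:\{\text{prismatic $F$-crystals on }X\}\longrightarrow\{\text{Breuil--Kisin modules on }\fD\},\\
\mathrm{ev}^{\et}&:\{\text{Laurent $F$-crystals on }X\}\longrightarrow\{\text{\'etale $\varphi$-modules on }\fD\}.
\end{align*}
\begin{enumerate}
\item Both functors are fully faithful. A Breuil--Kisin module is in the essential image of $\mathrm{ev}$ if and only if its \'etale $\varphi$-module is in that of $\mathrm{ev}^{\et}$.
\item They are both equivalences if and only if $\cO(1)$ has no $p$-th root on any connected finite \'etale cover of $X_{\bar K}$. This holds, for instance, if $X_{\bar K}$ contains a line.
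\end{enumerate}
\end{theorem}

Good embeddings are defined in Definition \ref{good}. They always exist, and if $K$ is ramified then every closed embedding not contained in a coordinate hyperplane is good. Applying the theorem to $Y\times\PP^2$ classifies $F$-crystals on a smooth projective $Y$ of any dimension (Corollary \ref{anyY}). For $Y=\Spec\cO_K$ the result is as follows.

\begin{corollary}\label{galois}
Let $\pi$ be a uniformizer of $K$, and let $\fD$ be the prismatic envelope of the plane
\[
\PP^2_{\cO_K}\longrightarrow\PP^5_W,\qquad (x_0:x_1:x_2)\longmapsto(x_0:x_1:x_2:\pi x_0:\pi x_1:\pi x_2).
\]
Continuous finite free $\ZZ_p$-representations of $G_K$ are equivalent to \'etale $\varphi$-modules on $\fD$. Lattices in crystalline representations of $G_K$ are equivalent to Breuil--Kisin modules on $\fD$.
\end{corollary}

There is no restriction on $p$, on the ramification, on the rank or on the weights. Part (1) of the theorem also shows that a local system on $X_K$ which has finite height on $\fD$ is crystalline (Corollary \ref{height}). Over the usual Breuil--Kisin prism, finite height implies potential semistability \cite{Ga} but not crystallinity. Finally, Galois cohomology is computed by $\varphi-1$ alone (Proposition \ref{cohomology}).

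The proof has two parts. The perfection of $\fD$ is the tower of preimages of $X$ under the power maps of $\PP^m$, a tower familiar from \cite{Sc1}. A Lefschetz theorem of Deligne \cite{FL} computes its fundamental group, and this gives a descent datum with Laurent coefficients. The main work is to show that the datum is integral. On an affine prism the corresponding assertion is false. On $\fD$ the ampleness of the normal bundle gives a finiteness theorem for coherent cohomology, which reduces integrality to a question about finitely many Laurent series in one variable.

The finiteness is modelled on Hartshorne's theorem for formal neighbourhoods \cite{Ha2}. The control of poles by comparison with $\Ainf$ follows the idea of the proof of Kisin's full faithfulness theorem in \cite[\S7]{BS2}. Fundamental groups of preimages under finite maps of $\PP^m$ were studied in \cite{SV}. We use, and do not reprove, the equivalences of \cite{Wu,BS2} recalled above. All our $F$-crystals are locally free. The reflexive ones, which are needed to account for all crystalline local systems in positive dimension \cite{GR,DLMS}, are not treated.

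\subsection*{Convention}

We use the language of \cite{BS1}. All prisms are bounded, and completions are $(p,I)$-adic unless marked otherwise. Schemes over $\ZZ_p$ are $p$-adically completed when we take their prismatic sites or their open subsets. We write $\Gamma^i$ for divided powers of modules and $\gamma_i(z)=z^i/i!$.

Let $E$ be the minimal polynomial of $\pi$ over $W$. Let $(\fS,(E))$ be the prism $W[[u]]$ with $\delta(u)=0$, let $\fm=(p,u)$, and let $\cO_{\cE}=\fS[\frac1u]^\wedge_p$. Let $C$ be a completed algebraic closure of $K$. We regard $\Ainf=W(\cO_C^\flat)$ and $W(\bar k)$ as prisms over $\fS$, by $u\mapsto[\pi^\flat]$ and $u\mapsto0$. Thus $E$ generates the kernel of $\theta:\Ainf\to\cO_C$. We put $\mu=[\epsilon]-1$, where $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)$.

An $\fS$-module is \emph{topologically free} if it is the $\fm$-adic completion of a free module. A complete and completely flat $\fS$-module, such as $\Ainf$, is topologically free: lift a basis modulo $\fm$.

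\section{Prisms}

In this section we construct $\fD$ and show that it has enough points.

\subsection{Envelopes and examples}

We first state the facts on prismatic envelopes that we need.

\begin{proposition}[{\cite[Construction 7.6, Example 7.9, Proposition 3.13]{BS1}}]\label{envelope}
Let $(A,(d))$ be a prism. Let $f_1,\dots,f_c\in A$ be Koszul-regular in $A/d$, and suppose that $R=A/(d,f_1,\dots,f_c)$ has bounded $p$-power torsion. Put $D=A\{f_1/d,\dots,f_c/d\}^\wedge$.
\begin{enumerate}
\item $(D,(d))$ is the initial prism over $A$ in which $d$ divides all the $f_i$.
\item $D/d$ is the $p$-completion of an increasing union of $R$-modules $\Fil_i$, $i\geq 0$, with graded pieces $\Gamma^i(\cN^\vee)$. Here $\cN^\vee$ is the conormal module of $A/d\to R$. This description is functorial in $(A,d,R)$.
\item Suppose that $A$ is completely flat over a prism $(A_0,(d))$ and that $R$ is $p$-completely flat over $A_0/d$. Then $D$ is completely flat over $A_0$, and its formation commutes with completed base change in $A_0$.
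\end{enumerate}
\end{proposition}

From now on $X$ is a smooth projective $\cO_K$-scheme with geometrically connected fibres of dimension $n$. Let $P=\PP^m_W$, with the $\delta$-structure for which the coordinates $t_1,\dots,t_m$ of each standard chart satisfy $\delta(t_i)=0$. A \emph{Teichm\"uller point} is a point of $P(W(\bar k))$ of the form $([a_0]:\dots:[a_m])$.

\begin{definition}\label{good}
A closed immersion of $W$-schemes $X\subset P$ is a \emph{good embedding} if $X$ lies in no coordinate hyperplane, and no Teichm\"uller point lies on $X$ modulo $p^2$.
\end{definition}

\begin{example}\label{double}
If $K$ is ramified, there is no $W$-algebra map $\cO_K\to W(\bar k)/p^2$, so the second condition is empty.

For any $K$, let $s_0,\dots,s_r$ be nonzero sections of a line bundle which embed $X$ in $\PP^r_{\cO_K}$. Then
\[
(s_0:\dots:s_r:\pi s_0:\dots:\pi s_r):X\longrightarrow\PP^{2r+1}_W
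\]
is a closed immersion, because $\cO_K=W[\pi]$. It is good. Indeed, on the chart $s_i\neq0$ one of the coordinates restricts to $\pi$, and $E([a])\not\equiv0 \bmod p^2$ for all $a\in\bar k$.
\end{example}

Fix a good embedding. An open $U\subset X$ is \emph{small} if $U=X\cap V$, where $V$ is an affine open in a standard chart of $P$ with the following two properties.
\begin{itemize}
\item The ideal of $U$ in $V$ is generated by a regular sequence $d,f_1,\dots,f_c$ with $\delta(d)$ a unit.
\item The ideal of $U$ in $V_{\cO_K}$ is generated by a regular sequence.
\end{itemize}
An intersection of two small opens is small.

\begin{lemma}
The small opens form a basis of the topology of $X$.
\end{lemma}

\begin{proof}
Both immersions are regular, since all the schemes involved are regular. Let $x\in X(\bar k)$, and take a regular sequence generating the ideal of $X$ in $P$ near $x$. Evaluate it at the Teichm\"uller lift of $x$. All the values are divisible by $p$, and by assumption some member $d$ has value $pw$ with $w$ a unit. Evaluation commutes with $\delta$, and $\delta(pw)=\varphi(w)-p^{p-1}w^p$ is a unit. Hence $\delta(d)$ is a unit near $x$.
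\end{proof}

Every $(B,J)\in X_\prism$ is canonically a $\delta$-algebra over $W$. Let $h(B,J)$ be the set of $W$-morphisms $\Spf B\to P$ which respect $\delta$ and extend $\Spf(B/J)\to X$. Over a standard chart, it is the set of lifts $b_1,\dots,b_m\in B$ of the functions $t_1,\dots,t_m$ with $\delta(b_i)=0$.

\begin{proposition}\label{represent}
Let $U$ be small. The restriction of $h$ to $U_\prism$ is represented by a prism $(D(U),I)$, with $I$ principal and $D(U)/I$ free of $p$-torsion. Its product with any $(B,J)\in U_\prism$ with $J$ principal is representable by a flat cover of $B$. In particular $D(U)$ covers the final object of the topos of $U_\prism$.
\end{proposition}

\begin{proof}
Let $A$ be the $(p,d)$-completion of $\cO(V)$. It is noetherian and $\delta(d)$ is a unit, so $(A,(d))$ is a prism. An element of $h(B,J)$ is a $\delta$-map $\cO(V)\to B$ lifting $\cO(U)\to B/J$. It sends $d$ and the $f_i$ into $J$. It therefore extends to a map of prisms $A\to B$, and $J=dB$ by \cite[Lemma 3.5]{BS1}. So $h$ is represented by
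\[
D(U)=A\{f_1/d,\dots,f_c/d\}^\wedge.
\]
By Proposition \ref{envelope}(2), $D(U)/d$ is the $p$-completion of a free $\cO(U)$-module, and so it has no $p$-torsion.

Let $J=(d')$, and let $b_i\in B$ be arbitrary lifts of the $t_i$. The product of $B$ with $h$ is represented by $B\langle t_1,\dots,t_m\rangle\{(t_i-b_i)/d'\}^\wedge$. This is completely faithfully flat over $B$ by Proposition \ref{envelope}(2) and (3).
\end{proof}

For small $U'\subset U$, the universal property identifies $\Spf D(U')$ with the open part of $\Spf D(U)$ lying over $U'$, since $\delta$-structures extend along \'etale maps \cite[Lemma 2.18]{BS1}.

\begin{definition}
The \emph{prismatic envelope} $\fD$ of $X\subset P$ is the formal scheme obtained by gluing the $\Spf D(U)$.
\end{definition}

For $s\geq1$ let $D_s(U)$ be the $s$-fold product of $D(U)$ in $U_\prism$. It classifies $\delta$-lifts of the diagonal map $X\to P^s$. These prisms glue to a formal scheme $\fD_s$. If $d$ generates $I$, then $p,d$ is a regular sequence in $D_s(U)$, by Proposition \ref{represent}. In particular $D_s(U)\subset D_s(U)[\frac1I]^\wedge_p$.

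Let $D'_s(U)$ be the product of $D_s(U)$ and $\fS$ in $(\cO_K)_\prism$. It has two descriptions.
\begin{itemize}
\item It is $D_s(U)\langle u\rangle\{(u-\tilde\pi)/d\}^\wedge$, for any lift $\tilde\pi$ of $\pi$. So it is a flat cover of $D_s(U)$.
\item It is the envelope of Proposition \ref{envelope} for the prism $(\cO(V^s)\hat\otimes_W\fS,(E))$ and the ring $R=\cO(U)$. So it is topologically free over $\fS$.
\end{itemize}

\begin{remark}
We do not use the rings $\mathbf{A}_K^+$ of \cite[\S2]{Wu}, which cannot have the properties stated there for every $K$; compare \cite{Wa}. Suppose that a $\delta$-ring $W(k')[[y]]$ over $W[[q-1]]$, with $\delta(q)=0$, lifts the ring of integers of the cyclotomic field of norms $\mathbf{E}_K$. Write $dq/q=g\,dy$. The identity $\varphi^*(dq/q)=p\,dq/q$ shows that $g^p$ divides $g$ modulo $p$. As $\mathbf{E}_K/k((q-1))$ is separable, $g\not\equiv0 \bmod p$. So $g$ is a unit, and $\mathbf{E}_K/k((q-1))$ is unramified. The results of \cite[\S4]{Wu}, which we do use, are independent of these rings.
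\end{remark}

\subsection{Points of envelopes}

Fix $s$ and a small $U$, and write $D'=D'_s(U)$. Let $t_1,\dots,t_l$ be the coordinates of $V^s$. An \emph{$\Ainf$-point} of $D'$ is a map of prisms $D'\to\Ainf$ over $\fS$.

Let $B$ be $\Ainf$ or $W(\bar k)$, and put $D_B=D'\hat\otimes_\fS B$. We define a set $S_B$ of points of $U$, and for $x\in S_B$ elements $a_i\in B$, as follows.
\begin{itemize}
\item If $B=\Ainf$, then $S_B$ consists of the $x\in U(\cO_C)$ with $t_i(x)\neq0$ for all $i$, and $a_i=[t_i(x)^\flat]$ for a choice of $p$-power roots.
\item If $B=W(\bar k)$, then $S_B=U(\bar k)$ and $a_i=[t_i(x)]$.
\end{itemize}
The envelope of the point $x$ in $\cO(V^s)\hat\otimes_WB$ is
\[
Q_x=B\langle t_1,\dots,t_l\rangle\{(t_i-a_i)/E\}^\wedge,
\]
and there is a natural map of prisms $D_B\to Q_x$.

\begin{lemma}\label{topoints}
The map $D_B/(p,E)\to\prod_{x\in S_B}Q_x/(p,E)$ is injective.
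\end{lemma}

\begin{proof}
Put $\bar B=B/(p,E)$. We first check that $\cO(U)\otimes_{\cO_K}\bar B\to\prod_x\bar B$ is injective. For $\bar B=\bar k$ this holds because $U_{\bar k}$ is reduced. In the other case, write a nonzero element of $\cO(U)\hat\otimes\cO_C$ as $cg$, with $c\in\cO_C$ and $g$ nonzero at some point of $U(\bar k)$. No $t_i$ vanishes identically on the residue disc of that point, since $X$ lies in no coordinate hyperplane. So the disc contains some $x\in S_B$, and $g(x)$ is a unit. If $cg(x)\in p\cO_C$, then $c\in p\cO_C$, as required.

It is now enough to prove injectivity on the graded pieces of the filtrations in Proposition \ref{envelope}(2). There the map is the composite
\[
\Gamma^i(\cN^\vee)\otimes\bar B\longrightarrow\prod_x\Gamma^i(x^*\cN^\vee)/p\longrightarrow\prod_x\Gamma^i(x^*\Omega^1_{V^s})/p .
\]
The first arrow is injective by what we have just seen. The second is injective because $x^*\cN^\vee\to x^*\Omega^1_{V^s}$ is split injective, $X$ being smooth.
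\end{proof}

\begin{proposition}\label{dense}
The maps $(D'/E)\hat\otimes_{\cO_K}\cO_C\to\cO_C$ induced by the $\Ainf$-points of $D'$ are jointly injective.
\end{proposition}

\begin{proof}
Take $B=\Ainf$. The rings $D_B/E$ and $Q_x/E$ are $p$-complete and $p$-torsion free. By Lemma \ref{topoints} we may therefore replace $D_B$ by $Q=Q_x$. Put $z_i=(t_i-a_i)/E$.

Let $\Sigma\subset\Ainf$ be the multiplicative set generated by $p$ and the $\varphi^j(E)$ with $j\geq1$. It is stable under $\varphi$, and $\theta$ kills none of its elements. Suppose that $g\in Q$ satisfies $cg\in z_iQ$ for some $c\in\Sigma$. Since $\varphi(E)\varphi(z_i)=t_i^p-a_i^p\in Ez_iQ$, we get
\[
\varphi(E)\varphi(c)\varphi(g)\in Ez_iQ .
\]
As $Q/E$ is torsion free over $\cO_C$, this gives $\varphi(g)\in EQ$. So $\delta(g)=-g^p/p$ in $Q/E$. The displayed relation also shows that $\delta(g)=(\varphi(g)-g^p)/p$ satisfies the same hypothesis as $g$.

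By induction, $\delta^j(z_i)$ is a unit multiple of $\gamma_{p^j}(z_i)$ in $Q/E$. These elements generate $Q/E$ topologically over $\cO_C$. Hence every element of $Q/E$ can be written as
\[
g=\sum_{\alpha\in\mathbb{N}^l}c_\alpha\,\gamma_\alpha(z),\qquad c_\alpha\in\cO_C,\quad c_\alpha\to0 .
\]

For $\nu\in\ZZ_p^l$ there is a map of prisms $Q\to\Ainf$ with $t_i\mapsto[\epsilon]^{\nu_i}a_i$. Modulo $E$ it sends $z_i$ to $\nu_iw_i$, where $w_i=\theta(\mu/E)\,t_i(x)$ is a nonzero multiple of $\zeta_p-1$. So it sends $g$ to $\sum c_\alpha\gamma_\alpha(w)\nu^\alpha$. This is a restricted power series in $\nu$. If it vanishes on $\ZZ_p^l$, then all its coefficients vanish, and $g=0$.
\end{proof}

\begin{proposition}\label{frobinj}
The Frobenius of $D'/u$ is injective.
\end{proposition}

\begin{proof}
Take $B=W(\bar k)$. Then $D'/u\subset D_B$, and $D_B\subset\prod_xQ_x$ by Lemma \ref{topoints}. So it is enough to treat $Q=Q_x$. Put $z_i=(t_i-a_i)/p$. Then
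\[
\varphi(z_i)=\frac{(a_i+pz_i)^p-a_i^p}{p}=p\,g_i(z_i),
\]
where $g_i$ is a nonzero polynomial over $B$ with no constant term.

Let $S$ be the $p$-completed divided power polynomial ring over $B$ in the $z_i$. The displayed formula defines a Frobenius lift on $S$, since for $j\geq1$ both $\gamma_j(pg_i)$ and $\gamma_j(z_i)^p$ lie in $pS$. The universal property gives a $\delta$-map $Q\to S$. Conversely $z_i^p\in pQ$, so $Q$ contains all $\gamma_j(z_i)$ by \cite[Lemma 2.35]{BS1}. This gives a $\delta$-map $S\to Q$. Both composites fix the $z_i$, so $Q=S$.

Finally $S\subset B[\frac1p][[z_1,\dots,z_l]]$, and the semilinear substitution $z_i\mapsto p\,g_i(z_i)$ is injective on this ring.
\end{proof}

\section{Breuil--Kisin modules}

In this section $n\geq2$. We show that a Breuil--Kisin module on $\fD_s$ is determined by its \'etale $\varphi$-module.

\begin{definition}
Let $(A,I)$ be a prism. A \emph{Breuil--Kisin module} over $A$ is a finite projective $A$-module $N$ with an isomorphism $\varphi^*N[\frac1I]\cong N[\frac1I]$. An \emph{\'etale $\varphi$-module} is a finite projective $A[\frac1I]^\wedge_p$-module $M$ with an isomorphism $\varphi^*M\cong M$. We write $N^{\et}=N[\frac1I]^\wedge_p$, and $\varphi_N$ for the semilinear map given by the Frobenius structure.

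A Breuil--Kisin module on $\fD_s$ is a system of Breuil--Kisin modules $N(U)$ over the $D_s(U)$, for $U$ small, compatible with base change along inclusions of small opens. \'Etale $\varphi$-modules on $\fD_s$ are defined likewise. Compatible systems indexed by all of $X_\prism$ are called, respectively, \emph{prismatic $F$-crystals} and \emph{Laurent $F$-crystals} on $X$.
\end{definition}

Fix $s$. The rings $D_s'(U)/\fm$ form a quasi-coherent algebra $\cA$ on the special fibre $X_k$. By Proposition \ref{envelope}(2) it has an exhaustive increasing filtration with graded pieces $\Gamma^j(\cN^\vee)$, where $\cN$ now denotes the normal bundle of $X_k$ in $P^s_k$.

\begin{lemma}\label{finite}
Let $\mathcal{M}$ be a quasi-coherent $\cA$-module which is finite projective over $\cA$ on affine opens. Then $H^0(X_k,\mathcal{M})$ and $H^1(X_k,\mathcal{M})$ are finite dimensional over $k$.
\end{lemma}

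\begin{proof}
The bundle $\cN$ is a quotient of the tangent bundle of $P_k^s$ restricted to $X_k$. Since $X_k$ is embedded diagonally, the Euler sequence shows that $\cN$ is a quotient of a sum of copies of $\cO(1)$. Thus $\cN$ is ample. By Serre duality, for $a\in\ZZ$,
\[
H^i(X_k,\Gamma^j(\cN^\vee)(a))^\vee=H^{n-i}(X_k,\Sym^j\cN\otimes\omega_{X_k}(-a)).
\]
For $i<n$ and $j\gg0$ the right side vanishes \cite[\S3]{Ha1}. Cohomology commutes with direct limits, so $H^i(X_k,\cA(a))$ is finite dimensional for $i=0,1$.

The dual of $\mathcal{M}$ is generated over $\cA$ by a coherent $\cO_{X_k}$-submodule. So it is a quotient of some $\cA(-a)^b$. Dualizing gives an exact sequence
\[
0\longrightarrow\mathcal{M}\longrightarrow\cA(a)^b\longrightarrow\mathcal{M}'\longrightarrow0
\]
with $\mathcal{M}'$ of the same kind as $\mathcal{M}$. This proves that $H^0$ is finite dimensional for all such modules, including $\mathcal{M}'$. The long exact sequence then gives the claim for $H^1(X_k,\mathcal{M})$.
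\end{proof}

\begin{lemma}\label{minimal}
A bounded complex $C^\bullet$ of topologically free $\fS$-modules is homotopy equivalent to a complex $F^\bullet$ of topologically free modules with $F^i/\fm\cong H^i(C^\bullet/\fm)$.
\end{lemma}

\begin{proof}
Choose a complement of the cocycles in $C^i/\fm$. Lift a basis of it, and let $L^i\subset C^i$ be the closed span of the lifts. Then $L^i\oplus L^{i-1}\to C^i$, given by the inclusion and the differential, is injective modulo $\fm$. It is therefore split injective with topologically free cokernel $F^i$. The images form a contractible subcomplex with quotient $F^\bullet$.
\end{proof}

Let $N$ be a Breuil--Kisin module on $\fD_s$, and put $N'(U)=N(U)\otimes_{D_s(U)}D'_s(U)$. Choose a finite cover of $X$ by small opens $U_\alpha$. Let $C^\bullet$ be the alternating \v{C}ech complex of $N'$ for this cover, and put $H=H^0(C^\bullet)$. The terms of $C^\bullet$ are topologically free over $\fS$.

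\begin{proposition}\label{basechange}
The $\fS$-module $H$ is finite free, and $H^0(C^\bullet[\frac1u]^\wedge_p)=H\otimes_\fS\cO_\cE$.
\end{proposition}

\begin{proof}
The complex $C^\bullet/\fm$ computes the cohomology of the $\cA$-module $N'/\fm$. By Lemmas \ref{finite} and \ref{minimal}, $C^\bullet$ is homotopy equivalent to a complex $F^\bullet$ in nonnegative degrees with $F^0$ and $F^1$ finite free. So $H=\ker(F^0\to F^1)$. This is free, as $\fS$ is regular local of dimension two. The second claim follows because $\cO_\cE$ is flat over $\fS$.
\end{proof}

We also need the following bound on poles. It is \cite[Lemma 4.26]{BMS}, applied to $\varphi^*L$.

\begin{lemma}\label{poles}
If $L$ is a Breuil--Kisin module over $\Ainf$, then $(L\otimes W(C^\flat))^{\varphi=1}\subset L[1/\varphi^{-1}(\mu)]$.
\end{lemma}

\begin{theorem}\label{tate}
For every $s\geq1$, the functor $N\mapsto N^{\et}$ from Breuil--Kisin modules on $\fD_s$ to \'etale $\varphi$-modules on $\fD_s$ is fully faithful.
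\end{theorem}

\begin{proof}
Passing to the internal Hom, we must show that a $\varphi_N$-invariant global section $v$ of $N^{\et}$ lies in $N$. Any small open can be included in the cover, so it suffices to check this on the $U_\alpha$.

Since $E$ is a power of $u$ modulo $p$, the section $v$ gives an element of $H^0(C^\bullet[\frac1u]^\wedge_p)$. Let $h_1,\dots,h_r$ be a basis of $H$. By Proposition \ref{basechange},
\[
v=\sum_i c_ih_i,\qquad c_i\in\cO_\cE .
\]
Consider the ideal $\mathfrak{a}=\{f\in\fS: fv\in H\}$. The first three steps show that $\mathfrak{a}=\fS$.

\emph{Step 1: $\mathfrak{a}\not\subset(E)$.} Let $y$ run over the $\Ainf$-points of the rings $D'_s(U_\alpha)$, and let $N_y$ be the base change of $N$ along $y$. As $C^1$ has no $E$-torsion, $H/E\to C^0/E$ is injective. It maps a finite free $\cO_K$-module to the completion of a free one, so it stays injective after completed base change to $\cO_C$. By Proposition \ref{dense}, the map
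\[
(H/E)\otimes_{\cO_K}\cO_C\longrightarrow\prod_yN_y/E
\]
is injective. Hence there are points $y_1,\dots,y_r$ and linear forms $\lambda_j:N_{y_j}\to\Ainf$ such that the matrix $\Lambda=(\lambda_j(h_i(y_j)))_{i,j}$ satisfies $\theta(\det\Lambda)\neq0$.

By Lemma \ref{poles},
\[
\sum_ic_i\Lambda_{ij}=\lambda_j(v(y_j))\in\Ainf[1/\varphi^{-1}(\mu)].
\]
By Cramer's rule, $bc_i\in\Ainf$ for all $i$, where $b=\varphi^{-1}(\mu)^e\det\Lambda$ with $e$ large. Since $\theta(\varphi^{-1}(\mu))=\zeta_p-1$, we have $\theta(b)\neq0$.

Choose a topological basis of $\Ainf$ over $\fS$. The ideal $E\Ainf$ is closed and does not contain $b$. So some coordinate function $\ell:\Ainf\to\fS$ has $\ell(b)\notin(E)$. It extends to an $\cO_\cE$-linear map from $W(C^\flat)=\Ainf[\frac1u]^\wedge_p$ to $\cO_\cE$. Then $\ell(b)c_i=\ell(bc_i)\in\fS$, that is, $\ell(b)\in\mathfrak{a}$.

\emph{Step 2: $\mathfrak{a}=(u^a)$ for some $a\geq0$.} By Step 1 the $c_i$ lie in the fraction field of the factorial ring $\fS$. So $\mathfrak{a}=(f)$, where $f$ is their least common denominator. It is prime to $E$ by Step 1, and prime to $p$ because $\fS\cap p\cO_\cE=p\fS$. By Weierstrass preparation we may take $f$ to be a monic polynomial all of whose roots have positive valuation.

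Choose $w$ with $E^w\varphi_N(C^0)\subset C^0$. Then
\[
E^w\varphi(f)v=E^w\varphi_N(fv)\in H .
\]
So $f$ divides $E^w\varphi(f)$, and hence $\varphi(f)$. The valuations of the nonzero roots of $\varphi(f)$ are those of the nonzero roots of $f$, divided by $p$. A nonzero root of $f$ of largest valuation would therefore not be a root of $\varphi(f)$. So $f$ has no nonzero root.

\emph{Step 3: $a=0$.} Suppose that $a>0$, and put $g=u^av\in H$. Then
\[
E^w\varphi_N(g)=E^wu^{(p-1)a}g\in uC^0 .
\]
The linearization of $E^w\varphi_N$ is a map $\varphi^*N'(U_\alpha)\to N'(U_\alpha)$ which is bijective after inverting $E$. Modulo $u$ it is bijective after inverting $p$, and so it is injective. Thus $1\otimes g=0$ in $\varphi^*(N'(U_\alpha)/u)$. The module $N'(U_\alpha)/u$ is projective, so Proposition \ref{frobinj} gives $g\in uC^0$. As $C^1$ has no $u$-torsion, $g\in uH$. Then $u^{a-1}\in\mathfrak{a}$, a contradiction.

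\emph{Step 4: descent from $D'_s$ to $D_s$.} We now know that $v\in N'(U_\alpha)$. Modulo $p^j$, the section $v$ lies in $I^{-e}N(U_\alpha)/p^j$ for some $e$. Its class in $(I^{-e}N(U_\alpha)/N(U_\alpha))/p^j$ dies after base change to $D'_s(U_\alpha)$. This base change is completely faithfully flat, so the class is zero. Hence $v\in N(U_\alpha)/p^j$ for all $j$, and $v\in N(U_\alpha)$.
\end{proof}

\section{\'Etale $\varphi$-modules}

In this section we identify \'etale $\varphi$-modules on $\fD$ with representations of a fundamental group, and compute that group. We continue to assume $n\geq2$.

Let $[p^j]:\PP^m_K\to\PP^m_K$ be the $K$-morphism which raises the coordinates to the power $p^j$. Regard $X_K$ as a closed subscheme of $\PP^m_K$, and put
\[
X_j=[p^j]^{-1}(X_K),\qquad X_\infty=\varprojlim_jX_j^\diamond .
\]
By \cite[Corollary 3.8]{BS2} and rigid GAGA, Laurent $F$-crystals on $X$ are equivalent to $\ZZ_p$-local systems on $X_K$.

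\begin{proposition}\label{tower}
\'Etale $\varphi$-modules on $\fD$ are equivalent to $\ZZ_p$-local systems on $X_\infty$. Under this equivalence $\mathrm{ev}^{\et}$ is pullback along $X_\infty\to X_K$.
\end{proposition}

\begin{proof}
Let $U$ be small. Let $U_\infty$ be the generic fibre of the perfectoid ring $D(U)_{\mathrm{perf}}/I$. By \cite[Theorem 4.6]{Wu}, \'etale $\varphi$-modules over $D(U)$ and over its perfection are equivalent. By \cite[Proposition 3.2.7]{KL} and tilting, the latter are equivalent to $\ZZ_p$-local systems on $U_\infty$. This is functorial in the prism, and the equivalence of \cite[Corollary 3.8]{BS2} is assembled from these equivalences.

It remains to identify $U_\infty$ with the preimage in $X_\infty$ of the generic fibre of $U$. Let $(S,S^+)$ be an affinoid perfectoid $K$-algebra. A point of $U_\infty$ with values in it is a point of $U(S^+)$ together with an element of $h(W(S^{+\flat}),\ker\theta)$. The elements of $W(S^{+\flat})$ killed by $\delta$ are the Teichm\"uller lifts. So the extra datum is a compatible system of $p$-power roots of each coordinate $t_i$, which is a lift of the point to $X_\infty$.
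\end{proof}

We use Deligne's form of the connectedness theorem.

\begin{theorem}[{\cite[Theorem 9.1 and the proof of Theorem 9.2]{FL}}]\label{deligne}
Let $Z$ be a connected smooth complex projective variety of dimension at least $m+2$, and let $f=(f_1,f_2):Z\to\PP^m\times\PP^m$ be finite. Let $Z^\times\to Z$ be the $\mathbb{C}^\times$-bundle of isomorphisms $f_1^*\cO(-1)\to f_2^*\cO(-1)$, and let $Z_0\subset Z$ be the preimage of the diagonal. Then $Z_0$ is connected, and the tautological section $Z_0\to Z^\times$ induces an isomorphism of fundamental groups.
\end{theorem}

This is the Lefschetz theorem for the quasi-finite map $Z^\times\to\PP^{2m+1}$ which sends an isomorphism to its graph. The subset $Z_0$ is the preimage of a linear subspace of codimension $m+1$, near which the map is proper.

\begin{proposition}\label{pione}
The schemes $X_{j,\bar K}$ are connected, and the transition maps between their \'etale fundamental groups are surjective. For $j\geq1$, the map $\pi_1(X_{j,\bar K})\to\pi_1(X_{\bar K})$ is injective if and only if
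\begin{equation}\tag{$*$}
\text{$\cO(1)$ has no $p$-th root on any connected finite \'etale cover of $X_{\bar K}$.}
\end{equation}
\end{proposition}

\begin{proof}
By the Kummer sequence, $(*)$ says that $c_1(\cO(1))$ is nonzero modulo $p$ on every such cover. All the assertions are therefore insensitive to a change of algebraically closed field of characteristic zero, and we may work over $\mathbb{C}$.

Apply Theorem \ref{deligne} to $Z=X\times\PP^m$, with $f_1$ the inclusion of $X$ and $f_2=[p^j]$. Then $Z_0=X_j$. Writing $Z_j^\times$ for the bundle, we find that $X_j$ is connected and $\pi_1(X_j)=\pi_1(Z_j^\times)$. So $\pi_1(X_j)$ surjects onto $\pi_1(Z)=\pi_1(X)$, and the kernel is topologically generated by the loop in a fibre. The bundle $Z_{j+1}^\times$ is the pullback of $Z_j^\times$ along $\mathrm{id}\times[p]$, compatibly with the sections. So the transition maps send loop to loop, and they are surjective.

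Suppose that the loop has nontrivial image in a finite quotient $G$ of $\pi_1(Z_j^\times)$. It generates a cyclic normal subgroup $G_0$, and $G/G_0$ defines a connected finite \'etale cover $Y\to X$. For a prime $\ell$ dividing $|G_0|$, we obtain a class in $H^1(Z_j^\times\times_XY,\ZZ/\ell)$ which is nonzero on the loop. Conversely, such a class for some $Y$ and $\ell$ shows that the loop is nontrivial in the \'etale fundamental group.

By the Gysin sequence, such a class exists if and only if
\[
c_1(\cO_Y(1))-p^j\,c_1(\cO_{\PP^m}(1))=0\quad\text{in } H^2(Y\times\PP^m,\ZZ/\ell).
\]
For $j\geq1$ this means that $\ell=p$ and $c_1(\cO_Y(1))\equiv0 \bmod p$.
\end{proof}

\begin{theorem}\label{etale}
The functor $\mathrm{ev}^{\et}$ is fully faithful. It is an equivalence if and only if $(*)$ holds.
\end{theorem}

\begin{proof}
The category of finite \'etale covers of $X_\infty$ is the colimit of those of the $X_j$, by \cite[Proposition 11.23, Lemma 15.6]{Sc2} and rigid GAGA. So $\ZZ_p$-local systems on $X_\infty$ are continuous representations of $\varprojlim\pi_1(X_j)$. Each $\pi_1(X_j)$ is an extension of $G_K$ by $\pi_1(X_{j,\bar K})$. By Proposition \ref{pione}, the map $\varprojlim\pi_1(X_j)\to\pi_1(X_K)$ is surjective, and it is bijective exactly when $(*)$ holds.

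Restriction along a surjection of profinite groups is fully faithful. It is essentially surjective only if the surjection is bijective, since every finite group has a faithful representation over $\ZZ_p$. Now apply Proposition \ref{tower}.
\end{proof}

\begin{example}\label{line}
Condition $(*)$ holds if there is a map $\PP^1_{\bar K}\to X_{\bar K}$ of degree prime to $p$, because such a map lifts to every finite \'etale cover. It holds for smooth complete intersections of dimension at least two, embedded as in Example \ref{double}, because they are simply connected and their hyperplane class is not divisible. It fails for abelian schemes, where the pullback of any line bundle under multiplication by $p$ is a $p$-th power over $\bar K$.
\end{example}

\section{$\varphi$-modules and prismatic $F$-crystals}

We now combine the two preceding sections.

\begin{proof}[Proof of Theorem \ref{main}]
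Let $p_1,p_2:\fD_2\to\fD$ be the projections. By Proposition \ref{represent} and flat descent \cite[Proposition 2.7]{BS2}, a prismatic $F$-crystal on $X$ amounts to a Breuil--Kisin module $M$ on $\fD$ with an isomorphism
\[
\varepsilon:p_1^*M\longrightarrow p_2^*M
\]
of Breuil--Kisin modules on $\fD_2$, satisfying the cocycle condition on $\fD_3$. Laurent $F$-crystals have the same description in terms of \'etale $\varphi$-modules.

The functor $\mathrm{ev}^{\et}$ is fully faithful by Theorem \ref{etale}, and $\mathrm{ev}$ is clearly faithful. Let $(M,\varepsilon)$ and $(M',\varepsilon')$ be prismatic $F$-crystals, and let $g:M\to M'$ be a map of Breuil--Kisin modules. Then $g^{\et}$ comes from a map of Laurent $F$-crystals. So the identity $\varepsilon'\circ p_1^*g=p_2^*g\circ\varepsilon$ holds over each $D_2(U)[\frac1I]^\wedge_p$, and therefore over its subring $D_2(U)$. Thus $\mathrm{ev}$ is full.

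Next let $M$ be a Breuil--Kisin module on $\fD$ such that $M^{\et}$ comes from a Laurent $F$-crystal. The descent datum of that crystal is an isomorphism $(p_1^*M)^{\et}\to(p_2^*M)^{\et}$. By Theorem \ref{tate} with $s=2$, it comes from a unique isomorphism $\varepsilon:p_1^*M\to p_2^*M$. The cocycle condition can be checked over $D_3(U)[\frac1I]^\wedge_p$, where it holds. So $M$ comes from a prismatic $F$-crystal. The converse implication is clear, and this proves (1).

By (1), if $\mathrm{ev}^{\et}$ is an equivalence then so is $\mathrm{ev}$. Hence (2) follows from Theorem \ref{etale} and Example \ref{line}.
\end{proof}

\begin{corollary}\label{height}
Let $X$ and $\fD$ be as in Theorem \ref{main}; condition $(*)$ is not assumed. Let $\mathbb{L}$ be a $\ZZ_p$-local system on $X_K$. Then $\mathbb{L}$ is the \'etale realization of a prismatic $F$-crystal if and only if its \'etale $\varphi$-module on $\fD$ has the form $M^{\et}$ for a Breuil--Kisin module $M$. In that case $M$ is unique and $\mathbb{L}$ is crystalline.
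\end{corollary}

\begin{proof}
The criterion is Theorem \ref{main}(1), and uniqueness is Theorem \ref{tate}. The \'etale realization of a prismatic $F$-crystal is crystalline by \cite{GR,DLMS}.
\end{proof}

\begin{corollary}\label{anyY}
Let $Y$ be any smooth projective $\cO_K$-scheme with geometrically connected fibres. Embed $X=Y\times\PP^2$ by applying Example \ref{double} to a Segre embedding, and let $\fD$ be the prismatic envelope. Then $\ZZ_p$-local systems on $Y_K$ are equivalent to \'etale $\varphi$-modules on $\fD$, and prismatic $F$-crystals on $Y$ are equivalent to Breuil--Kisin modules on $\fD$.
\end{corollary}

\begin{proof}
The variety $X_{\bar K}$ contains a line, so both functors of Theorem \ref{main} are equivalences. Let $\rho:X\to Y$ be the projection and $\sigma$ a section. As $\PP^2$ is geometrically simply connected, $\rho^*$ and $\sigma^*$ are inverse equivalences on local systems. This proves the first claim.

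The \'etale realization of prismatic $F$-crystals on $X$ is fully faithful, by Theorems \ref{main} and \ref{tate}. A prismatic $F$-crystal $\cF$ on $X$ has the same local system as $\rho^*\sigma^*\cF$, so the two are isomorphic. Likewise any map $g$ between crystals pulled back from $Y$ equals $\rho^*\sigma^*g$. Since $\sigma^*\rho^*$ is the identity, $\rho^*$ is an equivalence on prismatic $F$-crystals.
\end{proof}

\begin{proof}[Proof of Corollary \ref{galois}]
Take $Y=\Spec\cO_K$ in Corollary \ref{anyY}. Prismatic $F$-crystals on $\cO_K$ are equivalent to lattices in crystalline representations by \cite[Theorem 1.2]{BS2}.
\end{proof}

\begin{remark}
The bound $n\geq2$ cannot be lowered. For the point $(1:\pi)$ of $\PP^1_W$ the envelope is $\Spf\fS$, and $\mathrm{ev}$ is Kisin's functor, which is not essentially surjective. For a line whose generic fibre meets the coordinate hyperplanes in $m+1\geq3$ distinct points, the $X_j$ are smooth curves of unbounded genus. They have covers which do not come from $K$, so $\mathrm{ev}^{\et}$ is not essentially surjective.
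\end{remark}

Herr's complex \cite{He} computes Galois cohomology from the two operators $\varphi-1$ and $\gamma-1$, where $\gamma$ generates $\Gamma$. We end by showing that on $\fD$ the second operator is replaced by Zariski cohomology. We define $R\Gamma(\fD,-)$ by the \v{C}ech complex of a finite cover by small opens.

\begin{proposition}\label{cohomology}
Let $\fD$ be the envelope of $\PP^n_{\cO_K}\subset\PP^{2n+1}_W$, embedded as in Example \ref{double}. Let $\cF$ be a prismatic or Laurent $F$-crystal on $\cO_K$, and let $M$ be its value on $\fD$. Then
\[
H^i((\cO_K)_\prism,\cF)\cong H^i(\fD,M)\qquad\text{for }i<n.
\]
If $\cF$ is the Laurent $F$-crystal of a representation $T$, then for $i<n$ the group $H^i(G_K,T)$ is the $i$-th cohomology of the fibre of
\[
\varphi-1:R\Gamma(\fD,M)\longrightarrow R\Gamma(\fD,M).
\]
\end{proposition}

\begin{proof}
Here $s=1$ and $\cN=\cO(1)^{n+1}$. So $\cA/\cO$ is filtered by sums of line bundles of negative degree on $\PP^n_k$, and its cohomology lies in degree $n$. Let $C^\bullet$ be the \v{C}ech complex of the rings $D'_1(U)$. By Lemma \ref{minimal}, the cone of $\fS\to C^\bullet$ is homotopy equivalent to a topologically free module placed in degree $n$.

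Let $\fS^\bullet$ be the \v{C}ech nerve of $\fS$ in $(\cO_K)_\prism$, and let $M_j$ be the pullback of $M$ to the product of $\fD$ with $\fS^j$. By Proposition \ref{envelope}(3), the \v{C}ech complex of $M_j$ is obtained from $C^\bullet$ by completed base change to $\fS^j$ and tensoring with $\cF(\fS^j)$, followed by $p$-completion in the Laurent case. So the cone of the map from $\cF(\fS^j)$ to this complex lies in degree $n$.

Now totalize over $j$. The prism $\fS$ covers the final object, and $D(U)\to D'_1(U)$ is a flat cover. By flat descent, the cone of $R\Gamma((\cO_K)_\prism,\cF)\to R\Gamma(\fD,M)$ lies in degrees $\geq n$. This proves the first claim. The same bound holds after taking fibres of $\varphi-1$, and on the left the fibre is $R\Gamma(G_K,T)$ by \cite[Corollary 3.7]{BS2}.
\end{proof}

\end{document}
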